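\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\begin{document}

\title{Absence of eigenvalues on universal covers of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplacian on the universal cover of a closed surface with infinite fundamental group has no eigenvalues, whatever the metric, and that the same holds after adding a bounded periodic potential. This answers the two-dimensional case of a question associated with Sunada. The result follows from a bound on the density of states: it is log-H\"older continuous for all bounded stationary potentials and conformal factors on the hyperbolic plane. The proof carries the dimension count of Bourgain and Klein over to a non-amenable geometry.
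\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian surface with infinite fundamental group, and let $V$ be a bounded measurable real function on $M$. Lifting $g$ and $V$ to the universal cover $\widetilde M$ gives the operator
\begin{equation}\label{cover}
H=-\Delta_g+V\quad\text{on}\quad L^2(\widetilde M).
\end{equation}
We ask whether $H$ can have an eigenvalue. For the torus, Floquet theory shows that it cannot. If $M$ has negative Euler characteristic, then $\widetilde M$ is conformal to the hyperbolic plane, and the deck group is not amenable. In this case we will exclude eigenvalues by showing that the density of states has no atoms. Periodicity plays no role in that argument, so we set it up for random operators.

We write $\HH$ for the hyperbolic plane, $\Delta$ for its Laplacian, and $dx$ for its area element. Unlabeled norms are $L^2$ norms, and $\chi_B$ is the indicator function of $B$. The Sobolev space $H^2(\HH)$ is the domain of $\Delta$. A constant $C_{a,b,\ldots}$ depends on the listed quantities only, and $A\lesssim B$ means $A\le CB$ with an absolute constant $C$.

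Let $\mathrm{PSL}_2(\R)$ act measurably on a standard probability space $(\Omega,\mathbb P)$, preserving $\mathbb P$. A jointly measurable function $V_\omega(x)$ is \emph{stationary} if $V_{\gamma\omega}(\gamma x)=V_\omega(x)$ for all $\gamma\in\mathrm{PSL}_2(\R)$. Given real stationary functions with
\begin{equation}\label{bounds}
A^{-1}\le\rho_\omega\le A\quad\text{and}\quad |V_\omega|\le V_\infty,
\end{equation}
we consider the self-adjoint operators
\begin{equation}\label{random}
H_\omega=-\rho_\omega^{-1}\Delta+V_\omega\quad\text{on}\quad L^2(\HH,\rho_\omega\,dx),
\end{equation}
with domain $H^2(\HH)$. Their density of states measure is
\begin{equation}\label{dos}
\nu(B)=\tfrac1{|\Lambda|}\,\E\tr\{\chi_\Lambda\,\chi_B(H_\omega)\,\chi_\Lambda\}.
\end{equation}
By stationarity, it does not depend on the bounded set $\Lambda\subset\HH$ of positive area $|\Lambda|$.

Coefficients $\rho,V$ invariant under a lattice $\Gamma_0$ are a special case: take $\Omega=\mathrm{PSL}_2(\R)/\Gamma_0$ and $V_{\gamma\Gamma_0}(x)=V(\gamma^{-1}x)$, and likewise for $\rho$. Then $\nu(B)$ is the average over $\Gamma_0\backslash\HH$ of the diagonal density of the spectral projection. The same device covers random coefficients whose law is invariant under a lattice, such as Anderson models with any bounded single-site distribution.

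Our main results are the following.

\begin{theorem}\label{thmcover}
For every closed connected surface $M$ with infinite fundamental group, every smooth metric $g$, and every real $V\in L^\infty(M)$, the operator \eqref{cover} has no eigenvalues.
\end{theorem}

\begin{theorem}\label{thmdos}
Let $H_\omega$ be as in \eqref{bounds} and \eqref{random}, and let $E_0\in\R$. If $E\le E_0$ and $0<\eps\le\frac12$, then
\begin{equation}\label{logholder}
\nu([E,E+\eps])\le\frac{C_{A,V_\infty,E_0}}{\left(\log\frac1\eps\right)^{1/31}}.
\end{equation}
In particular, any given energy is almost surely not an eigenvalue of $H_\omega$.
\end{theorem}

Since \eqref{logholder} depends on the coefficients only through \eqref{bounds}, it also has a deterministic consequence for compact surfaces.

\begin{corollary}\label{corclosed}
Let $Y$ be a closed orientable hyperbolic surface with injectivity radius at least $R\ge2$, and let $\rho,V$ be measurable functions on $Y$ satisfying \eqref{bounds}. Every eigenvalue $E\le E_0$ of $-\rho^{-1}\Delta+V$ on $Y$ has multiplicity at most $C_{A,V_\infty,E_0}\,|Y|\,(\log R)^{-1/31}$.
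\end{corollary}

Periodic Schr\"odinger operators on $\R^d$ have no eigenvalues, by a theorem of Thomas \cite{Th}; see \cite{Ku} for later developments. Kobayashi, Ono and Sunada \cite{KOS} found that eigenvalues do occur on certain infinite covers of closed manifolds. The question whether they occur on noncompact universal covers is associated with Sunada (see \cite{KOS,Su}). In negative curvature it is the cocompact case of the problem of continuity of the spectrum of Hadamard manifolds. The positive results of Xavier \cite{Xa} and of Donnelly and Garofalo \cite{DG} impose conditions on the geometry at infinity that a general periodic metric does not meet. Those of Ballmann and Polymerakis \cite{BP} concern homogeneous and asymptotically harmonic manifolds. Without a group action, Donnelly \cite{Do} constructed negatively curved examples with embedded eigenvalues. To our knowledge, Theorem~\ref{thmcover} was open even for $V=0$ and metrics of variable negative curvature.

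Log-H\"older continuity of the density of states was proved on $\Z^d$ by Craig and Simon \cite{CS}, and on $\R^d$, $d\le3$, by Bourgain and Klein \cite{BK}. For discrete operators on other graphs, see Bordenave, Sen and Vir\'ag \cite{BSV} and Bordenave \cite{Bo}. We know of no earlier bound for general stationary potentials on $\HH$. Several neighboring statements are false. There are eigenvalues of positive density for the Laplacian on $1$-forms on $\HH$, for strong constant magnetic fields on $\HH$ \cite{CH}, and for line graphs of hyperbolic tilings \cite{KFSH}.

Our proof rests on the idea of \cite{BK}. If the density of states of a tiny interval is not small, there are so many approximate eigenfunctions that one of them satisfies a long list of vanishing conditions, and a Carleman estimate then rules it out. In \cite{BK} the conditions are spread over large boxes. That is not possible on $\HH$, where the boundary of a set is always comparable to its area. We use instead the slabs between level sets of a harmonic function with periodic gradient. Such a function must have critical points, and the main difficulty is to obtain a Carleman estimate in spite of them. We arrange that they are all monkey saddles. Each saddle then forces a zero on the weighted complex gradient of the solution, and these zeros turn the gradient into an almost harmonic spinor. There are few of those on $\HH$.

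Other ingredients are borrowed. Cutting along a randomly shifted height function is modeled on the monotone labelings of \cite{BSV}. Holomorphic weights with critical points come from Bukhgeim \cite{Bu} and, on Riemann surfaces, Guillarmou and Tzou \cite{GT}. Multiplying the complex gradient by a holomorphic exponential and integrating along rays is a device from \cite{LMNN}.

Section~\ref{seccount} sets up the dimension count. Section~\ref{secschr} treats a single saddle (Lemma~\ref{lemlocal}), derives the Carleman estimate (Theorem~\ref{thmcarl}), and bounds the dimension of spaces of approximate solutions (Theorem~\ref{thmapprox}). The three results above are deduced in Subsection~\ref{subsecend}.

The restriction to dimension two comes from the use of holomorphic weights, and we prove nothing in higher dimensions. We also do not exclude singular continuous spectrum. The exponent $\frac1{31}$ has not been optimized.

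\section{Counting dimensions on the hyperbolic plane}\label{seccount}

All dimensions will be measured with respect to one auxiliary lattice, chosen for the holomorphic differential that it carries. It is unrelated to the surface $M$. Constants depending on this choice are regarded as absolute.

\subsection{A lattice and a holomorphic weight}\label{subsecweight}

Let $X=\Gamma\backslash\HH$ be the genus two curve $b^2=a^5-1$ with its hyperbolic metric. The holomorphic differential $da/b$ has a single zero $p_0$, at infinity, and this zero is double. Hence the line bundle $S=\mathcal O(p_0)$ is a square root of the canonical bundle. It has a holomorphic section $s$, with a simple zero at $p_0$, such that $s^2=da/b$. We give $S$ the Hermitian metric induced by the hyperbolic metric, and we lift $S$ and $s$ to $\HH$.

On $\HH$ we have $s^2=df$ for a holomorphic function $f=\vphi+i\vphi^*$, and
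\begin{equation}\label{periods}
f\circ\gamma=f+c_\gamma\quad\text{for}\quad\gamma\in\Gamma,
\end{equation}
where $\gamma\mapsto c_\gamma\in\mathbb C$ is a homomorphism. The function $\vphi$ is harmonic. Its differential is $\Gamma$-invariant, so its derivatives of each positive order are bounded.

The zeros of $s$ form one $\Gamma$-orbit $Z$. Near one of them we choose a holomorphic coordinate in which $f$ is a cube plus a constant, and we transport it by $\Gamma$. For a small fixed $r_0>0$ this gives disjoint discs $B_p=\{|z_p|<r_0\}$, $p\in Z$, with
\begin{equation}\label{cube}
f=f(p)+z_p^3\quad\text{on}\quad B_p .
\end{equation}
On these discs the Euclidean and hyperbolic metrics are uniformly comparable. By compactness of $X$, both $|s|$ and $|\nabla\vphi|$ are bounded below outside the discs $\{|z_p|<r_0/4\}$.

Finally, we fix a triangulation of $X$ by triangles bi-Lipschitz to a Euclidean one. We let $D\subset\HH$ be a fundamental domain consisting of one lift of each triangle.

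\subsection{An upper bound for the dimension of a covariant subspace}

Let $\Gamma$ act on a probability space, preserving the measure. We consider measurable families of bounded operators $T_\omega$ between spaces of $L^2$ sections of Hermitian bundles lifted from $X$. Such a family is \emph{covariant} if $T_{\gamma\omega}=\gamma T_\omega\gamma^{-1}$ for $\gamma\in\Gamma$. A family $\cF$ of closed subspaces is covariant if its orthogonal projections $Q_\omega$ are, and then we set
\begin{equation}
\Dim\cF=\E\tr\{\chi_DQ_\omega\chi_D\}.
\end{equation}
This is the von Neumann dimension \cite{At,LPV}. It is additive over direct sums.

Suppose $\cF_\omega$ consists of continuous sections of a line bundle. For an orthonormal basis $\{u_j\}$, the sum $\sum_j|u_j(x)|^2$ is the supremum of $|u(x)|^2$ over unit vectors $u\in\cF_\omega$. Therefore
\begin{equation}\label{supdim}
\norm u_\infty\le b\norm u\ \text{ for all }u\in\cF_\omega\quad\Longrightarrow\quad\Dim\cF\le|D|\,b^2 .
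\end{equation}

The next lemma is standard. It replaces the fact that $n$ linear conditions have a nonzero solution in any space of dimension greater than $n$.

\begin{lemma}\label{lemcount}
Let $\cF$ and $\cF'$ be covariant families of subspaces. If a covariant family of operators maps each $\cF_\omega$ injectively into $\cF'_\omega$, then $\Dim\cF\le\Dim\cF'$.
\end{lemma}

\begin{proof}
Call the operators $T_\omega$, and let $U_\omega$ be the partial isometry in the polar decomposition of $T_\omega Q_\omega$. It is covariant, and $U^*U=Q$, $UU^*\le Q'$. By invariance of the measure,
\[
\Dim\cF=\sum_{\gamma\in\Gamma}\E\norm{\chi_{\gamma D}U\chi_D}_{HS}^2
=\sum_{\gamma\in\Gamma}\E\norm{\chi_DU\chi_{\gamma^{-1}D}}_{HS}^2
=\E\tr\{\chi_DUU^*\chi_D\},
\]
and the right side is at most $\Dim\cF'$.
\end{proof}

\subsection{The low spectrum of the Dirac operator}

Consider the closed operator $\db$ on $L^2(\HH;S)$. Since $\HH$ is complete, its domain consists of all $\psi\in L^2$ with $\db\psi\in L^2$. Let $\Pi_t=\chi_{[0,t^2]}(\db^*\db)$. By the spectral theorem,
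\begin{equation}\label{gap}
\norm\psi\le t^{-1}\norm{\db\psi}\quad\text{if}\quad\Pi_t\psi=0 .
\end{equation}
The following bound can be read off from the Plancherel measure for spinors. We include a direct proof.

\begin{lemma}\label{lemdirac}
For $0<t\le1$ we have $\Dim\Ran\Pi_t\lesssim t$.
\end{lemma}

\begin{proof}
We use the disc model, with Euclidean area element $dA$, and trivialize $S$ by $\sqrt{dz}$. Up to constant factors,
\[
\norm\psi^2=\int\frac{|\psi|^2}{1-|z|^2}\,dA,\qquad
\norm{\db\psi}^2=\int|\psi_{\bar z}|^2(1-|z|^2)\,dA .
\]
Let $\psi\in\Ran\Pi_t$ with $\norm\psi=1$. For all $j\ge0$ we have $\norm{(\db^*\db)^j\psi}\le1$ and $\norm{(\db\db^*)^j\db\psi}\le t$. By elliptic regularity $\psi$ is smooth, and $|\psi|\lesssim1$, $|\psi_{\bar z}|\lesssim t$ for $|z|\le\frac12$.

Let $d(z)$ be the hyperbolic distance to $0$, and put $m=(1-td)_+$. Then $|m_{\bar z}|\lesssim t(1-|z|^2)^{-1}$, and the Cauchy--Pompeiu formula gives
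\[
\psi(0)=-\frac1\pi\int\frac{m_{\bar z}\psi+m\psi_{\bar z}}{z}\,dA .
\]
The region $|z|\le\frac12$ contributes $O(t)$. Moreover,
\[
\int_{d\le1/t}\frac{dA}{1-|z|^2}=2\pi\log\cosh\tfrac1{2t}\le\frac\pi t .
\]
By the Cauchy--Schwarz inequality, the region $|z|>\frac12$ contributes at most a constant times $t^{-1/2}(t\norm\psi+\norm{\db\psi})\le2t^{1/2}$. Thus $|\psi(0)|^2\lesssim t$. Every orientation-preserving isometry of $\HH$ lifts to $S$, so the same bound holds at every point. Now apply \eqref{supdim}.
\end{proof}

\section{Schr\"odinger operators on the hyperbolic plane}\label{secschr}

We will impose two kinds of linear conditions on a space of approximate solutions. Conditions of the first kind make a Carleman estimate hold for the weights $e^{\pm\tau\vphi}$. Conditions of the second kind make the function small on thin layers around widely spaced level sets of $\vphi$, where we can then switch from one weight to the other. Both kinds have small dimension, and together they leave only the zero function.

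\subsection{Local behavior near a critical point of the weight}

The weight $e^{\tau\re z^3}$ is large along three rays. A function that is under control in the weighted norm is nearly zero at the far end of each of them. Comparing the three rays gives two real conditions on its gradient at the origin. In this subsection norms are Euclidean and are taken over $B=\{|z|<r_0\}$.

Given $\Phi\in H^1(B)$, we write
\begin{equation}\label{decomp}
\Phi=h+R,\qquad R(z)=\frac1\pi\int_B\frac{\Phi_{\bar z}(\zeta)}{z-\zeta}\,dA(\zeta).
\end{equation}
The function $h$ is holomorphic in $B$. Young's inequality and the Cauchy estimates give
\begin{equation}\label{decompbd}
\norm R_{L^4}\lesssim\norm{\Phi_{\bar z}},\qquad
\sup_{|z|\le r_0/2}(|h|+|h'|)\lesssim\norm\Phi+\norm{\Phi_{\bar z}} .
\end{equation}

\begin{lemma}\label{lemlocal}
Let $\tau$ be larger than an absolute constant, and set $r=\tau^{-1/3}$. Let $v\in H^2(B)$ be real valued, and decompose
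\[
\Phi=e^{\tau z^3}\,\partial_z\big(e^{-\tau\re z^3}v\big)
\]
as in \eqref{decomp}. Then
\begin{equation}\label{localbd}
|h(0)|\lesssim r\norm\Phi+r^{-1/2}\norm{\Phi_{\bar z}}+r\norm v .
\end{equation}
\end{lemma}

\begin{proof}
Set $u=e^{-\tau\re z^3}v$, $T=r_0/4$, and $e_j=e^{2\pi ij/3}$ for $j=0,1,2$. We assume $r\le r_0/8$. If $z=\xi+ye_j$ with $|\xi|<r$ and $y\ge0$, then
$\re z^3=\re(y+\xi\bar e_j)^3\ge\frac12y^3-Cr^3$. Hence
\begin{equation}\label{valley}
|e^{-\tau z^3}|\lesssim e^{-\tau y^3/2}.
\end{equation}
Since $u$ is real, for almost every such $\xi$ we have
\begin{equation}\label{ray}
u(\xi+Te_j)-u(\xi)=2\re\int_{[\xi,\,\xi+Te_j]}e^{-\tau z^3}\Phi(z)\,dz .
\end{equation}
With $c_0=\int_0^\infty e^{-y^3}dy$, Cauchy's theorem and \eqref{valley} give
\[
\int_{[\xi,\,\xi+Te_j]}e^{-\tau z^3}dz=c_0re_j-\int_0^\xi e^{-\tau z^3}dz+O(e^{-c\tau}),
\]
where $c>0$ is absolute.

We insert $\Phi=h(0)+(h-h(0))+R$ into \eqref{ray}, multiply by $\bar e_j$, and sum over $j$. The terms that do not depend on $j$ cancel, because $\sum_j\bar e_j=0$. Since also $\sum_j\bar e_j^{\,2}=0$,
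\[
\sum_j\bar e_j\cdot2\re\big(h(0)c_0re_j\big)=3c_0r\,h(0).
\]
We obtain
\begin{align*}
r|h(0)|\lesssim{}&e^{-c\tau}|h(0)|+\sum_j|u(\xi+Te_j)|\\
&+\sum_j\int_0^Te^{-\tau y^3/2}\big(|h-h(0)|+|R|\big)(\xi+ye_j)\,dy .
\end{align*}

Now we average over the disc $|\xi|<r$. By \eqref{valley} and the Cauchy--Schwarz inequality, the terms with $u$ contribute $O(e^{-c\tau}r^{-1}\norm v)$. By \eqref{decompbd},
\[
|h-h(0)|(\xi+ye_j)\lesssim(y+r)\big(\norm\Phi+\norm{\Phi_{\bar z}}\big),
\]
so these terms contribute $O(r^2(\norm\Phi+\norm{\Phi_{\bar z}}))$. By H\"older's inequality, the average of $|R(\xi+ye_j)|$ is $O(r^{-1/2}\norm R_{L^4})$, so the terms with $R$ contribute $O(r^{1/2}\norm{\Phi_{\bar z}})$. For large $\tau$ the term $e^{-c\tau}|h(0)|$ is absorbed on the left. Dividing by $r$ gives \eqref{localbd}.
\end{proof}

\subsection{A Carleman estimate outside a subspace of small dimension}

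For $\tau\in\R$, let $\Delta_\tau v=e^{\tau\vphi}\Delta(e^{-\tau\vphi}v)$. This differential operator has real bounded coefficients, and it commutes with $\Gamma$ by \eqref{periods}.

\begin{theorem}\label{thmcarl}
There is an absolute constant $\tau_0$ with the following property. Let $\tau\ge\tau_0$ and $\tau^{-1/6}\le t\le1$. For each choice of sign there is a bounded $\Gamma$-equivariant linear operator
\[
J_\pm\colon H^2(\HH)\to L^2(\HH;S\oplus\overline S),
\]
whose range lies in a closed invariant subspace $\cF_\pm$ with $\Dim\cF_\pm\lesssim t$, such that
\begin{equation}\label{carleman}
\norm v\lesssim t^{-1}\tau^{-1/6}\norm{\Delta_{\pm\tau}v}\quad\text{for all}\quad v\in\ker J_\pm .
\end{equation}
\end{theorem}

\begin{proof}
Replacing $f,s,z_p$ by $-f,is,-z_p$ exchanges the two signs, so we treat the sign $+$. Let $r=\tau^{-1/3}$.

We first construct the operator. To $v\in H^2(\HH)$ we associate the $(1,0)$-form
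\begin{equation}
\Phi=e^{\tau f}\,\partial(e^{-\tau\vphi}v)=e^{i\tau\vphi^*}(\partial v-\tau v\,\partial\vphi).
\end{equation}
Since $f$ is holomorphic, $|\db\Phi|$ is a constant multiple of $|\Delta_\tau v|$. On each disc $B_p$ we write $\Phi=(h_p+R_p)\,dz_p$ as in \eqref{decomp}. Fix a smooth function $\kappa$, equal to $1$ for $|z|\le r_0/4$ and supported in $|z|<r_0/2$. We set
\begin{equation}
\widetilde\Phi=\Phi-\sum_{p\in Z}\kappa(z_p)\big(R_p+h_p(0)\big)\,dz_p,\qquad\psi=\widetilde\Phi/s .
\end{equation}
For $|z_p|<r_0/4$ we have $\widetilde\Phi=(h_p-h_p(0))\,dz_p$, which is holomorphic and vanishes at $p$. The zeros of $s$ are simple, so $\psi$ is a section of $S$ that is holomorphic on these small discs. Outside them $|s|$ is bounded below. It follows from \eqref{decompbd} that $\norm\psi\lesssim\norm\Phi+\norm{\db\Phi}$. On $B_p$ the coefficient of $\db\widetilde\Phi$ is that of $(1-\kappa)\db\Phi$ minus $\kappa_{\bar z}(R_p+h_p(0))$. Hence
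\begin{equation}\label{errors}
\lVert\Phi-\widetilde\Phi\rVert+\norm{\db\psi}\lesssim\norm{\db\Phi}+\Big(\sum_{p\in Z}|h_p(0)|^2\Big)^{1/2}.
\end{equation}

We define
\[
J_0v=e^{-i\tau\vphi^*}\Pi_t\psi,\qquad J_+v=\big(J_0v,\ \overline{J_0\bar v}\big).
\]
Both operators are bounded and complex linear. Replacing $v$ by $v\circ\gamma$ replaces $\Phi$ by $e^{-i\tau\operatorname{Im}c_\gamma}\gamma^*\Phi$. The maps $\Phi\mapsto\psi$ and $\Pi_t$ commute with $\Gamma$, and the factor $e^{-i\tau\vphi^*}$ cancels the unimodular constant. So $J_0$ is equivariant. Its range lies in that of the projection $e^{-i\tau\vphi^*}\Pi_te^{i\tau\vphi^*}$, which commutes with $\Gamma$ and has the same dimension as $\Pi_t$. Lemma~\ref{lemdirac} now provides $\cF_+$.

We turn to \eqref{carleman}. The kernel of $J_+$ is invariant under complex conjugation, and $\Delta_\tau$ is a real operator. We may thus assume that $v$ is real and $\Pi_t\psi=0$. For real $v$, the quantity $\norm\Phi^2$ is a constant multiple of
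\[
\norm{\nabla v-\tau v\nabla\vphi}^2=\norm{\nabla v}^2+\tau^2\norm{v\nabla\vphi}^2 .
\]
The cross term vanishes because $\vphi$ is harmonic. Outside the discs $\{|z_p|<r\}$ we have $\tau|\nabla\vphi|\gtrsim\tau r^2=r^{-1}$, by \eqref{cube}. On these discs we use the Poincar\'e inequality
\[
\int_{|z|<r}v^2\lesssim r^2\int_{|z|<2r}|\nabla v|^2+\int_{r<|z|<2r}v^2 .
\]
Together these give
\begin{equation}\label{hardy}
\norm v\lesssim r\norm\Phi .
\end{equation}

By \eqref{cube}, the coefficient of $\Phi$ on $B_p$ is a unimodular constant times the function in Lemma~\ref{lemlocal}. We square \eqref{localbd}, sum over $p$, and use \eqref{hardy}:
\begin{equation}\label{zeros}
\Big(\sum_{p\in Z}|h_p(0)|^2\Big)^{1/2}\lesssim r\norm\Phi+r^{-1/2}\norm{\db\Phi}.
\end{equation}
Since $s$ is bounded, \eqref{gap} gives $\lVert\widetilde\Phi\rVert\lesssim\norm\psi\le t^{-1}\norm{\db\psi}$. Combining this with \eqref{errors} and \eqref{zeros}, we get
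\[
\norm\Phi\lesssim t^{-1}r\norm\Phi+t^{-1}r^{-1/2}\norm{\db\Phi}.
\]
As $t^{-1}r\le\tau^{-1/6}$, the first term on the right can be absorbed when $\tau_0$ is large. Then \eqref{hardy} yields $\norm v\lesssim t^{-1}r^{1/2}\norm{\Delta_\tau v}$, which is \eqref{carleman}.
\end{proof}

\subsection{Spaces of approximate solutions}

\begin{theorem}\label{thmapprox}
Let $K\ge1$ and $0<\eps\le\frac12$. Let $\cF$ be a covariant family of closed subspaces of $L^2(\HH)$, all contained in $H^2(\HH)$. Suppose that for each $\omega$ there is a function $W_\omega$ with $|W_\omega|\le K$ such that
\begin{equation}\label{approx}
\norm{(-\Delta+W_\omega)u}\le K\eps\norm u\quad\text{for all}\quad u\in\cF_\omega .
\end{equation}
Then
\begin{equation}
\Dim\cF\le C_K\left(\log\tfrac1\eps\right)^{-1/31}.
\end{equation}
\end{theorem}

\begin{proof}
On $\cF_\omega$ we have $\norm u_\infty\lesssim\norm u_{H^2}\lesssim K\norm u$, so \eqref{supdim} gives
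\begin{equation}\label{trivial}
\Dim\cF\lesssim K^2 .
\end{equation}
We may therefore assume that $\ell=\log\frac1\eps$ exceeds any given function of $K$. We set
\begin{equation}\label{params}
\tau=\ell^{6/31},\qquad L=\ell^{25/31},\qquad t=C_*K\tau^{-1/6},
\end{equation}
where $C_*\ge1$ is an absolute constant fixed at the end. Then $e^{\tau L}=\frac1\eps$. For large $\ell$ we have $\tau\ge\max\{\tau_0,K\}$, $L\ge10$, and $\tau^{-1/6}\le t\le1$.

We enlarge the probability space by an independent uniform variable $\theta\in\R/2L\Z$, and let $\Gamma$ act by
\[
\gamma(\omega,\theta)=(\gamma\omega,\ \theta-\re c_\gamma).
\]
This action preserves the measure, and $\Dim\cF$ is unchanged. By \eqref{periods}, the height $\vartheta(x)=\vphi(x)+\theta\in\R/2L\Z$ is covariant. So is every object defined below in terms of $\vartheta$. We introduce the weight and the layers
\begin{equation}
w=e^{\tau\dist(\vartheta,\,2L\Z)},\qquad\Xi_j=\{x\in\HH;\ \dist(\vartheta(x),L\Z)\le j\}.
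\end{equation}
Note that $1\le w\le\frac1\eps$ and $|\nabla w|\lesssim\tau w$.

Choose a smooth function $\beta\colon\R/2L\Z\to[0,1]$, equal to $1$ on $[2,L-2]$ and supported in $(1,L-1)$, with $|\beta'|+|\beta''|\lesssim1$. Put $\beta_\pm=\beta(\pm\vartheta)$. Outside $\Xi_2$ we have $\beta_++\beta_-=1$ and $\nabla\beta_\pm=0$. Near $\supp\beta_\pm$ the weight $w$ is locally a constant multiple of $e^{\pm\tau\vphi}$. Hence multiplication by $w\beta_\pm$ is bounded on $H^2(\HH)$, and
\begin{equation}\label{conj}
\Delta_{\pm\tau}(w\beta_\pm u)=w\,\Delta(\beta_\pm u).
\end{equation}

Next we subdivide each triangle of $X$ in the standard way into $\lceil\tau^2\rceil^2$ cells, and we lift the cells to $\HH$. There are $O(\tau^4)$ cells in $D$. A function $v$ with mean zero on a cell satisfies $\norm v\lesssim\tau^{-2}\norm{\nabla v}$ on that cell. Call a cell \emph{marked} if it meets $\Xi_3$. Since $\vphi$ is Lipschitz, each cell is marked with probability $O(1/L)$. Let $\cF_0\subset L^2(\HH)$ be the space of functions that are constant on each marked cell and zero elsewhere, and let $Q_0$ be the orthogonal projection onto it. Its dimension is the expected number of marked cells in $D$, so
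\begin{equation}\label{dimlayers}
\Dim\cF_0\lesssim\tau^4/L .
\end{equation}

Consider the covariant family of bounded operators
\begin{equation}
Tu=\big(J_+(w\beta_+u),\ J_-(w\beta_-u),\ Q_0(wu)\big)
\end{equation}
from $\cF_\omega$ to $\cF_+\oplus\cF_-\oplus\cF_0$, where $J_\pm$ and $\cF_\pm$ come from Theorem~\ref{thmcarl}. We claim that $T$ is injective for every $(\omega,\theta)$.

Suppose instead that $u\in\cF_\omega$ satisfies $Tu=0$ and $\norm{wu}=1$. From \eqref{approx} and $1\le w\le\frac1\eps$ we get
\begin{equation}\label{lap}
\norm{w\Delta u}\le K\norm{wu}+K\norm u\le2K .
\end{equation}
Let $0\le\zeta\le1$ be a Lipschitz function with $|\nabla\zeta|\lesssim1$. Integrating $\zeta^2w^2\bar u\,\Delta u$ by parts gives
\begin{equation}\label{cacc}
\norm{\zeta w\nabla u}^2\lesssim K\norm{wu}_{L^2(\supp\zeta)}+\tau^2\norm{wu}^2_{L^2(\supp\zeta)} .
\end{equation}
Taking $\zeta=1$, we find $\norm{\nabla(wu)}\lesssim\tau$. Since $Q_0(wu)=0$, the function $wu$ has mean zero on every marked cell. These cells cover $\Xi_3$, so
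\begin{equation}\label{smalllayer}
\norm{wu}_{L^2(\Xi_3)}\lesssim\tau^{-2}\norm{\nabla(wu)}\lesssim\tau^{-1}.
\end{equation}
Now take for $\zeta$ a function of $\vartheta$ that equals $1$ on $\Xi_2$ and is supported in $\Xi_3$. Then \eqref{cacc} and \eqref{smalllayer} give $\norm{w\nabla u}_{L^2(\Xi_2)}\lesssim1$. The derivatives of $\beta_\pm$ are bounded and supported in $\Xi_2$, so with \eqref{lap} we obtain
\[
\norm{w\Delta(\beta_\pm u)}\lesssim K .
\]
Since $J_\pm(w\beta_\pm u)=0$, it follows from \eqref{carleman}, \eqref{conj}, and \eqref{params} that
\[
\norm{w\beta_\pm u}\lesssim Kt^{-1}\tau^{-1/6}=C_*^{-1}.
\]
Consequently,
\[
1=\norm{wu}\le\norm{w\beta_+u}+\norm{w\beta_-u}+\norm{wu}_{L^2(\Xi_2)}\le C_1\big(C_*^{-1}+\tau^{-1}\big),
\]
where $C_1\ge1$ is absolute and does not depend on $C_*$. With $C_*=2C_1$ and $\ell$ so large that $\tau>2C_1$, this is impossible. The claim follows.

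Lemma~\ref{lemcount}, Theorem~\ref{thmcarl}, and \eqref{dimlayers} now give
\[
\Dim\cF\lesssim t+\tau^4/L\lesssim K\ell^{-1/31}+\ell^{-1/31}.\qedhere
\]
\end{proof}

\subsection{Stationary operators and closed surfaces}\label{subsecend}

\begin{proof}[Proof of Theorem~\ref{thmdos}]
Since $H_\omega\ge-V_\infty$, we may assume $E\ge-V_\infty-1$. We restrict the action on $\Omega$ to the lattice $\Gamma$, and we regard
\[
\cF_\omega=\Ran\chi_{[E,E+\eps]}(H_\omega)
\]
as a closed subspace of $L^2(\HH,dx)$. Multiplication by $\rho_\omega^{1/2}$ is covariant, and it maps $\cF_\omega$ bijectively onto the corresponding spectral subspace of $\rho_\omega^{1/2}H_\omega\rho_\omega^{-1/2}$. Applying Lemma~\ref{lemcount} in both directions, and \eqref{dos} with $\Lambda=D$, we get
\[
\Dim\cF=|D|\,\nu([E,E+\eps]).
\]
For $u\in\cF_\omega$, the spectral theorem and \eqref{bounds} give
\[
\norm{(-\Delta+\rho_\omega(V_\omega-E))u}=\norm{\rho_\omega(H_\omega-E)u}\le A\eps\norm u .
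\]
Thus Theorem~\ref{thmapprox} applies with $K=A(2V_\infty+|E_0|+1)$, and \eqref{logholder} follows.

In particular $\nu(\{E\})=0$. By \eqref{dos}, for each ball $\Lambda$ we have $\chi_{\{E\}}(H_\omega)\chi_\Lambda=0$ almost surely. Exhausting $\HH$ by countably many balls shows that $\chi_{\{E\}}(H_\omega)=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcover}]
Passing to a double cover if necessary, we assume that $M$ is orientable. If $M$ has genus at least two, the uniformization theorem identifies \eqref{cover} with $-\rho^{-1}\Delta+V$ on $L^2(\HH,\rho\,dx)$. Here $\rho$ and $V$ satisfy \eqref{bounds} and are invariant under a cocompact lattice $\Gamma_0$. Form the stationary family over $\mathrm{PSL}_2(\R)/\Gamma_0$ described in the introduction. All its members are unitarily equivalent to $H$. An eigenvalue of $H$ would therefore be an eigenvalue of every $H_\omega$, contrary to Theorem~\ref{thmdos}.

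If $M$ is a torus, then $\widetilde M$ is conformal to $\R^2$ with a periodic conformal factor $\rho$. An eigenfunction with eigenvalue $E$ would be a nonzero $L^2$ solution of $(-\Delta_{\R^2}+\rho(V-E))u=0$. The potential is bounded and periodic, so this is excluded by Thomas's theorem \cite{Th}, or by \cite[Theorem~1.1]{BK}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corclosed}]
Let $H_Y$ be the operator on $Y$, let $H$ be its lift to $\HH$, and let $\nu$ be the density of states of $H$. Put
\[
c=V_\infty+1,\qquad\lambda_0=\sqrt{E+c},\qquad T=R/\sqrt A .
\]
Fix an even Schwartz function $q\ge0$ with $q(0)=1$ and $\supp\hat q\subset[-1,1]$, and set
\[
k(\lambda)=q(T(\lambda-\lambda_0))+q(T(\lambda+\lambda_0)).
\]
The function $k$ is even, and $\supp\hat k\subset[-T,T]$. The wave equation for $H+c$ propagates with speed at most $\sqrt A$. So the kernel of $k(\sqrt{H+c})$ vanishes at distances greater than $R$. The kernel on $Y$ is the sum of its translates under the deck group. Nontrivial deck transformations move every point by at least $2R$, so only the identity contributes on the diagonal. The multiplicity of $E$ is therefore at most
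\[
\tr k(\sqrt{H_Y+c})=|Y|\int k(\sqrt{E'+c})\,d\nu(E').
\]

The argument for \eqref{trivial} gives $\nu((-\infty,E'])\le C_{A,V_\infty}(1+|E'|)^2$. Hence the integral is bounded by $C_{A,V_\infty,E_0}$ for all $R\ge2$, and we may assume that $R$ is large. The energies with $|\sqrt{E'+c}-\lambda_0|\le T^{-1/2}$ form an interval of length at most $C_{V_\infty,E_0}T^{-1/2}$. By Theorem~\ref{thmdos} they contribute at most $C_{A,V_\infty,E_0}(\log R)^{-1/31}$. By the rapid decay of $q$, the remaining energies contribute at most $C_{A,V_\infty,E_0}T^{-1}$.
\end{proof}

\begin{thebibliography}{LMNN}

\bibitem[At]{At} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque \textbf{32--33} (1976), 43--72.

\bibitem[BP]{BP} W. Ballmann and P. Polymerakis, \emph{On the spectrum of certain Hadamard manifolds}, SIGMA \textbf{19} (2023).

\bibitem[Bo]{Bo} C. Bordenave, \emph{Logarithmic regularity of spectral measures on infinite graphs}, arXiv:2606.03006.

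\bibitem[BSV]{BSV} C. Bordenave, A. Sen and B. Vir\'ag, \emph{Mean quantum percolation}, J. Eur. Math. Soc. \textbf{19} (2017), 3679--3707.

\bibitem[BK]{BK} J. Bourgain and A. Klein, \emph{Bounds on the density of states for Schr\"odinger operators}, Invent. Math. \textbf{194} (2013), 41--72.

\bibitem[Bu]{Bu} A. L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. \textbf{16} (2008), 19--33.

\bibitem[CH]{CH} A. Comtet and P. J. Houston, \emph{Effective action on the hyperbolic plane in a constant external field}, J. Math. Phys. \textbf{26} (1985), 185--191.

\bibitem[CS]{CS} W. Craig and B. Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983), 207--218.

\bibitem[Do]{Do} H. Donnelly, \emph{Negative curvature and embedded eigenvalues}, Math. Z. \textbf{203} (1990), 301--308.

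\bibitem[DG]{DG} H. Donnelly and N. Garofalo, \emph{Riemannian manifolds whose Laplacians have purely continuous spectrum}, Math. Ann. \textbf{293} (1992), 143--161.

\bibitem[GT]{GT} C. Guillarmou and L. Tzou, \emph{Calder\'on inverse problem with partial data on Riemann surfaces}, Duke Math. J. \textbf{158} (2011), 83--120.

\bibitem[KOS]{KOS} T. Kobayashi, K. Ono and T. Sunada, \emph{Periodic Schr\"odinger operators on a manifold}, Forum Math. \textbf{1} (1989), 69--79.

\bibitem[KFSH]{KFSH} A. J. Koll\'ar, M. Fitzpatrick, P. Sarnak and A. A. Houck, \emph{Line-graph lattices: Euclidean and non-Euclidean flat bands, and implementations in circuit quantum electrodynamics}, Comm. Math. Phys. \textbf{376} (2020), 1909--1956.

\bibitem[Ku]{Ku} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. \textbf{53} (2016), 343--414.

\bibitem[LPV]{LPV} D. Lenz, N. Peyerimhoff and I. Veseli\'c, \emph{Groupoids, von Neumann algebras and the integrated density of states}, Math. Phys. Anal. Geom. \textbf{10} (2007), 1--41.

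\bibitem[LMNN]{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili and F. Nazarov, \emph{The Landis conjecture on exponential decay}, arXiv:2007.07034.

\bibitem[Su]{Su} T. Sunada, \emph{Fundamental groups and Laplacians}, in: Geometry and Analysis on Manifolds, Lecture Notes in Math. \textbf{1339}, Springer, 1988, 248--277.

\bibitem[Th]{Th} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.

\bibitem[Xa]{Xa} F. Xavier, \emph{Convexity and absolute continuity of the Laplace--Beltrami operator}, Math. Ann. \textbf{282} (1988), 579--585.

\end{thebibliography}

\end{document}
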